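\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{clry}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{example}{Example}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\mR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\br}[1]{\langle #1 \rangle}
\newcommand{\tn}[1]{[\![ #1 ]\!]}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
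\DeclareMathOperator{\mdiv}{div}
\DeclareMathOperator{\Ric}{Ric}
\newcommand{\Rm}{\mathrm{Rm}}

\begin{document}

\title[Partial data on arbitrary manifolds]{The Calder\'on problem with
partial data on arbitrary manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the partial data Calder\'on problem for the Schr\"odinger equation
in dimensions $n \geq 3$. On any compact connected smooth Riemannian manifold
with boundary, we prove that a complex potential in $L^{2n/3}$ is determined
by Dirichlet and Neumann data on two open subsets of the boundary, as soon as
these subsets meet. No limiting Carleman weight, flatness condition or ray
transform is needed. This settles the local data problem for bounded
potentials, in particular in Euclidean domains. We also show that products of
solutions with boundary values supported in any given open set span a dense
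subspace of $L^2$. The proofs rest on a Carleman estimate for a pair of
equations near the diagonal of a negatively curved manifold, a degenerating
family of conformal metrics, and quantitative Runge approximation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this article is the recovery of a coefficient of an elliptic
equation from measurements on a small piece of the boundary. Let $(M,g)$ be a
compact connected $C^\infty$ Riemannian manifold with nonempty $C^\infty$
boundary and $n=\dim(M)\geq 3$. The basic example is the closure of a
Euclidean domain. To a potential $q$ and open sets
$\Gamma_D,\Gamma_N\subset\partial M$ one associates the partial Cauchy data
\begin{align*}
C_{g,q}^{\Gamma_D,\Gamma_N}=\{(u|_{\Gamma_D},\partial_\nu u|_{\Gamma_N})\,;\,
 &(-\Delta_g+q)u=0 \text{ in } M,\ u\in H^2(M),\\
 &\supp(u|_{\partial M})\subset\Gamma_D\}.
\end{align*}
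The metric is known, and the task is to find $q$ from this set. The case
$\Gamma_D=\Gamma_N=\Gamma$, with $\Gamma$ an arbitrary nonempty open set, is
called the local data problem.

With full data, uniqueness holds in Euclidean domains \cite{SU} and on certain
manifolds that are conformal to a piece of a cylinder $\mR\times M_0$
\cite{DKSaU}, \cite{DKLS}. For partial data in dimensions $n\geq3$, the
results closest to ours concern the following situations:
\begin{enumerate}
\item $M\subset\mR^n$, and either $\Gamma_D,\Gamma_N$ are neighborhoods of the
two faces of $\partial M$ defined by an exterior point (Kenig, Sj\"ostrand,
and Uhlmann \cite{KSU}), or the inaccessible boundary is flat or spherical
(Isakov \cite{I});
\item $M$ is conformal to a piece of $\mR\times M_0$ and the inaccessible
boundary is flat in the direction of $\mR$; a continuous potential is then
recovered in regions where a ray transform on $M_0$ is injective (Kenig and
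Salo \cite{KS});
\item $M\subset\mR^3$ is strictly convex and the potential is supported away
from $\Gamma$; it is then recovered near $\Gamma$ (Uhlmann and Wang
\cite{UW});
\item $\Gamma$ is arbitrary, and $M$, $g$, $q$ are unknown but real-analytic
(C\^arstea, Liimatainen, Lin, and Trad \cite{CLLT});
\item $\Gamma$ is arbitrary, $q=0$, and the unknown is a $C^\infty$ metric or
a $C^\infty$ scalar conductivity (the OpenAI preprint \cite{OAI}).
\end{enumerate}
The linearized local data problem was solved for the Euclidean Laplacian in
\cite{DKSjU}, and for real-analytic backgrounds by Busch, Liimatainen, and
Uhlmann \cite{BLU}. For $n=2$ see \cite{IUY}. The nonlinear local data problem
for potentials in dimensions $n\geq3$ is listed as open in \cite{BLU}, even in
Euclidean space.

In this paper we solve it on every $(M,g)$, for potentials in $L^{2n/3}(M)$.
Equality of the data implies that $q_1-q_2$ is orthogonal to products $u_1u_2$
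of solutions. We regard $u_1u_2$ as the restriction to the diagonal of
$u_1(x)u_2(y)$, and enlarge the class of test functions to all $H(x,y)$ that
solve the first equation in $x$ and the second in $y$. Such functions can be
constructed in a tube around the diagonal by an $L^2$ method. The required
convexity comes from a conformal metric of negative curvature, which can
always be found locally. When the tube is made thin near a point, the
potentials become negligible there, and $H(z,z)$ can be prescribed
approximately.

Several of these ideas have earlier sources. Functions solving one equation in
each variable, their continuation from a cross, and the passage to shrinking
neighborhoods of the diagonal are central in \cite{OAI}. There a mixed Green
kernel is continued and estimated by spherical harmonics, in the manner of
tensor tomography \cite{PSU}. Our argument may be seen as a dual version of
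that strategy. In place of the estimate on spheres we use a Bochner identity
on the product manifold, which is stable under rough perturbations. No result
of \cite{OAI} is used. The existence argument is modelled on H\"ormander's
$L^2$ method for $\bar\partial$ \cite{H65}. Lemma \ref{lemma_cross} is a cross
theorem in the spirit of \cite{Z}, and its proof uses the quantitative Runge
argument of R\"uland and Salo \cite{RS}.

The paper is organized as follows. The main theorems are stated in Section
\ref{sec_results}, and Section \ref{sec_euclidean} specializes them to
Euclidean domains. Section \ref{sec_carleman} proves the Carleman estimate and
the resulting solvability statement. Section \ref{sec_solutions} constructs
solutions with prescribed behavior on the diagonal. Section \ref{sec_local}
localizes the orthogonality relation, and Section \ref{sec_proofs} completes
the proofs.

\section{Statement of results} \label{sec_results}

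Throughout the paper $(M,g)$ is as in the introduction, potentials are complex
valued, and
$$
p=\frac{2n}{3}.
$$
We do not assume that $0$ is not a Dirichlet eigenvalue.

\begin{thm} \label{thm_main}
Let $q_1,q_2\in L^{p}(M)$, and let $\Gamma_D,\Gamma_N\subset\partial M$ be
open sets with $\Gamma_D\cap\Gamma_N\neq\emptyset$. Then
$$
C_{g,q_1}^{\Gamma_D,\Gamma_N}=C_{g,q_2}^{\Gamma_D,\Gamma_N}
\implies q_1=q_2 \text{ in } M.
$$
\end{thm}

For bounded potentials, \cite{KS} defines the Cauchy data with $L^2$
solutions. Equality of those data implies equality of ours, by elliptic
regularity. In \cite[Theorems 2.1, 2.2 and 2.4]{KS} the sets $\Gamma_D$ and
$\Gamma_N$ share an accessible set $\Gamma_a$. Whenever $\Gamma_a$ is
nonempty, Theorem \ref{thm_main} upgrades the conclusions of those theorems to
global uniqueness and removes their geometric hypotheses.

Theorem \ref{thm_main} follows from a density statement. Write
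$$
\cS_q^\Gamma=\{u\in W^{2,p}(M)\,;\,(-\Delta_g+q)u=0,\
\supp(u|_{\partial M})\subset\Gamma\}.
$$
Since $p>n/2$, these functions are continuous on $M$.

\begin{thm} \label{thm_density}
Let $q_1,q_2\in L^p(M)$ and let $\Gamma\subset\partial M$ be open and
nonempty. If $f\in L^2(M)$ and
$$
\int_M fu_1u_2\,dV_g=0\quad\text{for all } u_j\in\cS_{q_j}^\Gamma,
$$
then $f=0$.
\end{thm}

With $q_1=q_2$ this solves the linearized local data problem at any potential
in $L^p$, without the analyticity assumed in \cite{BLU}. The condition
$\Gamma_D\cap\Gamma_N\neq\emptyset$ cannot simply be dropped, as the following
instance of the isospectral examples of \cite{DKN} shows.

\begin{example}
Let $M=[0,1]\times M_0$ with $M_0$ closed, $\Gamma_D=\{0\}\times M_0$ and
$\Gamma_N=\{1\}\times M_0$. Let $q=q(t)\geq0$. On the $\lambda$-eigenspace of
$-\Delta_{M_0}$, the map from Dirichlet data on $\Gamma_D$ to Neumann data on
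$\Gamma_N$ is multiplication by $-1/s(1)$, where $s''=(q+\lambda)s$, $s(0)=0$,
$s'(0)=1$. The number $s(1)$ is the same for $q(t)$ and $q(1-t)$.
\end{example}

We prove no uniqueness result for disjoint sets, so \cite[Theorem 2.3]{KS} is
not contained in ours. Our proof also does not reach the scale invariant
exponent $n/2$, which is known for full data on admissible manifolds
\cite{DKS}.

\begin{question}
Does Theorem \ref{thm_main} hold for potentials in $L^{n/2}(M)$?
\end{question}

We will use the following standard facts. Since $p>n/2$ and $p\geq2$,
multiplication by $q\in L^p$ is compact from $W^{2,t}$ to $L^t$ on bounded
sets when $2\leq t\leq p$. Thus the usual elliptic theory applies. In
particular, $L^2_{loc}$ solutions of $(-\Delta_g+q)u=0$ lie in
$W^{2,p}_{loc}$, with interior bounds in terms of their $L^2$ norms.

\begin{definition}
Let $P_1$ and $P_2$ be Schr\"odinger operators with potentials in $L^p_{loc}$,
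acting in the variables $x$ and $y$ respectively. A \emph{joint solution} is a
function $H(x,y)\in L^2_{loc}$ with $P_1H=P_2H=0$.
\end{definition}

On a product of two open sets, the square integrable joint solutions form the
Hilbert tensor product of the two spaces of square integrable solutions.
Applying the interior bound in each variable shows that joint solutions are
continuous, and that their $L^2$ norms control their values on compact
subsets.

\section{The Euclidean case} \label{sec_euclidean}

Let $\Omega\subset\mR^n$, $n\geq3$, be a bounded connected open set with
smooth boundary, and let $\Gamma\subset\partial\Omega$ be open and nonempty.
By Theorem \ref{thm_main}, data on $\Gamma$ determine any potential in
$L^{2n/3}(\Omega)$, whatever the shape of $\partial\Omega\setminus\Gamma$. In
three dimensions this covers all square integrable potentials. For the
conductivity equation $\mdiv(\gamma\nabla u)=0$, with Dirichlet-to-Neumann map
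$\Lambda_\gamma$, we get the following result. The $C^\infty$ case is in
\cite{OAI}.

\begin{clry}
Let $\gamma_1,\gamma_2\in C^2(\overline\Omega)$ be positive. If
$\Lambda_{\gamma_1}h|_\Gamma=\Lambda_{\gamma_2}h|_\Gamma$ for all
$h\in H^{1/2}(\partial\Omega)$ supported in $\Gamma$, then
$\gamma_1=\gamma_2$.
\end{clry}
\begin{proof}
We use the reduction recalled in \cite[Section 3]{KS}. By boundary
determination, $\gamma_1$ and $\gamma_2$ have the same Cauchy data on
$\Gamma$, and then the potentials
$q_j=\gamma_j^{-1/2}\Delta\gamma_j^{1/2}$ have the same partial Cauchy data.
Hence $q_1=q_2$. Now $\gamma_1^{1/2}-\gamma_2^{1/2}$ solves
$(-\Delta+q_1)u=0$ with zero Cauchy data on $\Gamma$, so it vanishes.
\end{proof}

\section{Carleman estimate} \label{sec_carleman}

In this section $(X,G)$ is a complete simply connected Riemannian manifold of
dimension $n\geq3$. We assume that there are a smooth function
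$\eps:X\to(0,1]$ with $\inf\eps>0$, and constants $A_k$, such that
\begin{gather}
\sec\leq-\eps^2,\quad \abs{\Rm}+\abs{\nabla\eps}\leq A_0\eps,\quad
\abs{\nabla^k\Rm}\leq A_k\eps^2\ \ (k\geq1), \label{curv}\\
\int_X\eps^2m^2\,dV\leq A_0\int_X\abs{\nabla m}^2\,dV,\qquad
m\in C_c^\infty(X). \label{hardy}
\end{gather}
Here $\sec$ is the sectional curvature and $\Rm$ the curvature tensor. Such a
manifold has bounded geometry. Like every complete simply connected manifold
of nonpositive curvature, it satisfies the Sobolev inequality \cite{HS}
\begin{equation} \label{sobolev}
\norm{m}_{L^{2n/(n-2)}}\leq C_n\norm{\nabla m}_{L^2},\qquad m\in C_c^\infty(X).
\end{equation}

Fix $R\geq1$. Implied constants in this section depend only on $n$, $R$ and
finitely many $A_k$. It is essential that they do not depend on $\inf\eps$, or
on the large parameter $\tau\geq1$.

Let $d=d(x,y)$ be the distance, put $\rho=d^2/2$, and consider the tube
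$\cT=\{d<R\}\subset X\times X$. On $\cT$ we write $\eps=\eps(x)$. This is
comparable to the value of $\eps$ at any point of the geodesic from $x$ to
$y$. Define
$$
b=(1-d^2/R^2)^{-1},\qquad a=\tau b^6,\qquad \mu=1+ad^2,
$$
and let the weight $\phi$ be the function of $\rho$ with $\phi'=a$ and
$\phi(0)=0$. Primes on functions of $\rho$ denote derivatives in $\rho$. We
have
\begin{equation} \label{sizes}
0\leq a^{(k)}\lesssim ab^k,\qquad b^3\leq\tau^{-1/2}a^{1/2},\qquad
b^2\lesssim\mu,\qquad d^2\leq\mu/a.
\end{equation}
Let $\cH=L^2(\cT,e^{-\phi}dV)$, with norm $\norm{\,\cdot\,}$.

On $T_xX\oplus T_yX$ put $J_\pm(\xi,\eta)=(\xi,\pm\eta)$, and let
$$
L_\pm=\mdiv J_\pm\nabla=\Delta_x\pm\Delta_y.
$$
Let $\Pi:T_yX\to T_xX$ be parallel transport along the geodesic, and set
$$
Dw=\nabla_xw+\Pi\nabla_yw,\qquad D'w=\nabla_xw-\Pi\nabla_yw.
$$
We write $(\xi,\eta)^\perp$ for the pair of components orthogonal to the
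geodesic, and $\nabla^\perp w=(\nabla w)^\perp$. Since
$\Pi\nabla_y\rho=-\nabla_x\rho$, we have $\abs{\nabla\rho}^2=2d^2$, and any
function $h$ of $\rho$ satisfies
\begin{equation} \label{radial}
\begin{gathered}
Dh=0,\qquad \nabla^\perp h=0,\qquad L_-h=h'L_-\rho,\\
\br{J_-\nabla h,\nabla w}=h'\br{\nabla_x\rho,Dw}.
\end{gathered}
\end{equation}

\begin{lemma} \label{lemma_geometry}
Let $e=L_+\rho-2n$. On $\cT$ one has $e\geq0$,
$\abs{\nabla^2\rho}\lesssim1$, $\abs{\nabla\Pi}\lesssim\eps d$, and
\begin{equation} \label{rho_bounds}
\abs{\nabla^ke}\lesssim\eps d^{2-k},\qquad
\abs{\nabla^kL_-\rho}\lesssim\eps^2d^{3-k}\qquad(0\leq k\leq2).
\end{equation}
Moreover, for $Y=(\xi,\eta)$ and some constant $c\gtrsim1$,
\begin{equation} \label{hessian}
\nabla^2\rho(Y,Y)\geq\abs{\xi-\Pi\eta}^2+c\eps^2d^2\abs{Y^\perp}^2.
\end{equation}
\end{lemma}
\begin{proof}
Write $y=\exp_xv$ and $\gamma(t)=\exp_xtv$. Let $\cR(t)\leq0$ be the matrix of
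$\Rm(\cdot,\dot\gamma)\dot\gamma$ in a parallel orthonormal frame. By bounded
geometry and nonpositive curvature, the map $(x,v)\mapsto(x,y)$, its inverse,
and the frame have uniformly bounded derivatives in normal coordinates.

Let $S''+\cR S=0$, $S(0)=0$, $S'(0)=I$, and put
$\Phi(\cR)=\tr(S'(1)S(1)^{-1})$. Then
$$
\Delta_y\rho=\Phi(\cR),\qquad \Delta_x\rho=\Phi(\cR(1-\cdot)),\qquad
\Phi(0)=n.
$$
On the convex set of nonpositive $\cR$ with a given bound, we have
$\abs{S(1)^{-1}}\leq1$, so all derivatives of $\Phi$ are bounded. The matrix
$\cR(t)$ is a quadratic form in $v$ whose coefficients are $O(\eps)$ together
with their derivatives in $(x,v)$. The difference $\cR(t)-\cR(1-t)$ is an
integral of $\nabla\Rm$ along $\gamma$. It is therefore a cubic form in $v$
whose coefficients are $O(\eps^2)$ together with their derivatives. The mean
value theorem gives \eqref{rho_bounds}. The claims $e\geq0$ and
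$\abs{\nabla^2\rho}\lesssim1$ are standard comparison results. The bound for
$\nabla\Pi$ holds because $\nabla\Pi$ is an integral of
$\Rm(\dot\gamma,\mathcal J)$ with $\mathcal J$ a Jacobi field.

If $\mathcal J$ is the Jacobi field with endpoint values $\xi$ and $\eta$, the
second variation formula reads
$$
\nabla^2\rho(Y,Y)=\int_0^1
\big(\abs{\mathcal J'}^2-\br{\cR\mathcal J,\mathcal J}\big)\,dt.
$$
The first term contributes at least $\abs{\xi-\Pi\eta}^2$. The second is
$\gtrsim\eps^2d^2\int\abs{\mathcal J^\perp}^2dt$, and
$\sup\abs{\mathcal J^\perp}\lesssim\norm{\mathcal J^\perp}_{L^2}$ by the
Jacobi equation.
\end{proof}

The Carleman estimate will control the norm
$$
\tn{w}^2=\int_\cT\big(\abs{L_+w}^2+\abs{L_-w}^2+a\abs{Dw}^2
+\eps^2\mu\abs{\nabla w}^2+a\eps^2\mu^2\abs{w}^2\big)e^{-\phi}\,dV.
$$
We need two elementary inequalities for $w\in C_c^\infty(\cT)$. First,
integration by parts gives, for any smooth $\beta>0$,
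\begin{equation} \label{caccioppoli}
\norm{\beta^{1/2}\nabla w}^2\lesssim\norm{L_+w}^2+\norm{\beta w}^2
+\norm{\beta^{1/2}\abs{\nabla(\phi-\log\beta)}w}^2.
\end{equation}
Second, let $\beta\geq0$ be a smooth function of $\rho$ and put
$m(x)^2=\int\beta\abs{w}^2dV(y)$. For $\xi\in T_xX$, integration by parts in
$y$ and $D\beta=0$ give
$$
\br{\xi,\nabla m^2}=\int\beta\big(2\re\,\bar w\br{\xi,Dw}
+\abs{w}^2\mdiv_y(\Pi^{-1}\xi)\big)\,dV(y).
$$
Thus $m$ is Lipschitz and
\begin{equation} \label{kato}
\abs{\nabla m(x)}^2\lesssim\int\beta\big(\abs{Dw}^2
+\eps^2d^2\abs{w}^2\big)\,dV(y).
\end{equation}

\begin{lemma} \label{lemma_scalar}
For $\tau$ large and $w\in C_c^\infty(\cT)$,
$$
\tn{w}^2\lesssim\norm{L_+w}^2+\norm{L_-w}^2+\norm{a^{1/2}Dw}^2
+\norm{a^{1/2}\eps d\,\nabla^\perp w}^2.
$$
\end{lemma}
\begin{proof}
Denote the right side by $I$. All integrals in this proof are taken against
$e^{-\phi}dV$. Put
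$$
I_0=\int a\eps^2\abs{w}^2,\qquad I_1=\int\eps^2\mu\abs{\nabla w}^2,\qquad
I_2=\int a\eps^2\mu^2\abs{w}^2.
$$
From \eqref{hardy} and \eqref{kato} with $\beta=ae^{-\phi}$ we get
\begin{equation} \label{izero}
I_0\lesssim I+\tau^{-1}I_2.
\end{equation}
For $\beta=\eps^2/\mu$ we have $\abs{\nabla(\phi-\log\beta)}^2\lesssim a\mu$
by \eqref{sizes}. So \eqref{caccioppoli} gives
\begin{equation} \label{lowgrad}
\int\eps^2\mu^{-1}\abs{\nabla w}^2\lesssim I+I_0.
\end{equation}

Next we use the Rellich identity: for a real vector field $Z$, the function
$$
2\re\,(L_+w)\br{Z,\nabla\bar w}-(\mdiv Z)\abs{\nabla w}^2
+2\re\br{\nabla_{\nabla w}Z,\nabla\bar w}
$$
is a divergence. With $Z=\eps^2e^{-\phi}\nabla\rho$ this yields
$$
\int a\eps^2\big(2\abs{\br{\nabla\rho,\nabla w}}^2
-2d^2\abs{\nabla w}^2\big)\lesssim\norm{L_+w}^2+\int\eps^2\abs{\nabla w}^2.
$$
The vectors $\nabla\rho$ and $J_-\nabla\rho$ form an orthogonal basis of the
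directions not seen by $\nabla^\perp$. By \eqref{radial}, the bracket on the
left is therefore at least
$2d^2(\abs{\nabla w}^2-2\abs{\nabla^\perp w}^2-\abs{Dw}^2)$. Hence
$I_1\lesssim I+\int\eps^2\abs{\nabla w}^2$. The Cauchy--Schwarz inequality and
\eqref{lowgrad} now give $I_1\lesssim I+I_0$.

Finally, the field $a\eps^2\mu e^{-\phi}\nabla\rho$ has divergence
$-a\eps^2\mu(2ad^2+O(b))e^{-\phi}$. Integrating this against $\abs{w}^2$ and
using $b\lesssim\mu^{1/2}$, we obtain
$$
I_2\lesssim\int ab\eps^2\mu\abs{w}^2+(I_1I_2)^{1/2}
\lesssim I_0^{1/4}I_2^{3/4}+(I_1I_2)^{1/2}.
$$
So $I_2\lesssim I_0+I_1\lesssim I+I_0$, and \eqref{izero} completes the proof.
\end{proof}

The next lemma is the source of the exponent $p=2n/3$.

\begin{lemma} \label{lemma_potential}
Let $V\in L^p(X)$ be regarded as a function of $x$ or of $y$. For $\tau$ large
and $w\in C_c^\infty(\cT)$, one has
$\norm{Vw}\lesssim\norm{V}_{L^p}\tn{w}$.
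\end{lemma}
\begin{proof}
By symmetry we may take $V=V(x)$. Let $\ell\leq1/\tau$ be dyadic, and let
$\cT_\ell=\{1/2<a\ell\leq1\}$. Cover $X$ by balls $B_i$ of radius $\ell$ whose
doubles have bounded overlap. Suppose that $B_i\times\{y\}$ meets $\cT_\ell$.
By \eqref{sizes}, the set $2B_i\times\{y\}$ lies in $\cT$, and on it
$1/4\leq a\ell\leq2$ and $\phi$ has bounded oscillation.

Let $1/t=1/2-1/p$. The interior $H^2$ estimate and the embedding
$H^2\subset L^t$, scaled to size $\ell$, give
$$
\norm{Vw(\cdot,y)}_{L^2(B_i)}\lesssim\ell^{-3/2}\norm{V}_{L^p(B_i)}
\big(\norm{w}_{L^2(2B_i)}+\ell^2\norm{\Delta_xw}_{L^2(2B_i)}\big).
$$
Put $V_\ell=\ell^{-3/2}\sum_i\norm{V}_{L^p(B_i)}1_{2B_i}$. Since $p\leq n$, we
have $\norm{V_\ell}_{L^n}\lesssim\ell^{-1/2}\norm{V}_{L^p}$. Let
$\beta_\ell\in[0,1]$ be a smooth function of $\rho$ that equals $1$ where
$1/4\leq a\ell\leq2$ and is supported where $1/8\leq a\ell\leq4$. Put
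$m(x)^2=\int\beta_\ell\abs{w}^2e^{-\phi}dV(y)$. Then
$$
\norm{1_{\cT_\ell}Vw}^2\lesssim\int_XV_\ell^2m^2\,dV
+\norm{V}_{L^p}^2\norm{\beta_\ell^{1/2}\Delta_xw}^2.
$$
By H\"older's inequality, \eqref{sobolev} and \eqref{kato}, the first term is
$$
\lesssim\norm{V}_{L^p}^2\int_\cT\beta_\ell\,a
\big(\abs{Dw}^2+\eps^2d^2\abs{w}^2\big)e^{-\phi}\,dV.
$$
It remains to sum over $\ell$ and to recall that $2\Delta_x=L_++L_-$.
\end{proof}

We come to the main estimate. Let $L_\pm^*=e^{\phi}L_\pm e^{-\phi}$ be the
formal adjoints in $\cH$.

\begin{prop} \label{prop_carleman}
For $\tau$ large and $w_\pm\in C_c^\infty(\cT)$,
$$
\tn{w_+}^2+\tn{w_-}^2\lesssim
\norm{L_+^*w_++L_-^*w_-}^2+\norm{L_+w_--L_-w_+}^2.
$$
\end{prop}
\begin{proof}
Denote the right side by $Q$, and put $u_\pm=e^{-\phi}w_\pm$. In this proof
all integrals and inner products are taken against $e^{\phi}dV$. For
$i,k\in\{+,-\}$, the adjoint of $L_k$ for this measure is
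$$
L_k^\dagger=e^{-\phi}L_ke^{\phi}=L_k+2\br{J_k\nabla\phi,\nabla\,\cdot\,}+c_k,
\qquad c_k=L_k\phi+\br{J_k\nabla\phi,\nabla\phi}.
$$
Thus $Q=\int\abs{L_+u_++L_-u_-}^2+\int\abs{L_+^\dagger u_--L_-^\dagger u_+}^2$.
Put
$$
N^2=\tn{w_+}^2+\tn{w_-}^2+\int a^2\mu\abs{u_+}^2.
$$
As $\abs{\nabla\phi}^2\leq2a\mu$, this quantity dominates
\begin{equation} \label{controlled}
\int\big(a^2\mu\abs{u_+}^2+a\abs{Du_-}^2+\eps^2\mu\abs{\nabla u_-}^2
+a\eps^2\mu^2\abs{u_-}^2\big).
\end{equation}

\emph{Step 1: a Bochner identity.} The tensors $J_\pm$ are parallel, and
$L_+$ commutes with $L_-$. Bochner's formula on each factor gives
\begin{align*}
L_i\br{J_k\nabla\phi,\nabla u}={}&\br{J_k\nabla L_i\phi,\nabla u}
+\br{J_k\nabla\phi,\nabla L_iu}\\
&+2\tr(J_i\nabla^2\phi\,J_k\nabla^2u)+2\Ric(J_k\nabla\phi,J_i\nabla u).
\end{align*}
We also have $\nabla c_k=\nabla L_k\phi+2(\nabla^2\phi)J_k\nabla\phi$, and
\begin{align*}
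e^{-\phi}\mdiv\big(e^{\phi}J_k(\nabla^2\phi)J_i\nabla u\big)={}&
\tr(J_i\nabla^2\phi\,J_k\nabla^2u)+\br{\nabla L_k\phi,J_i\nabla u}\\
&+(\Ric+\nabla^2\phi)(J_k\nabla\phi,J_i\nabla u).
\end{align*}
When these are inserted in $[L_k^\dagger,L_i]$, the Ricci terms cancel, and we
find
\begin{multline*}
(L_iu,L_kv)-(L_k^\dagger u,L_i^\dagger v)
=\int\Big(4\nabla^2\phi(J_i\nabla u,J_k\nabla\bar v)\\
+2\br{J_i\nabla L_k\phi-J_k\nabla L_i\phi,\nabla u}\bar v
-(L_ic_k)u\bar v\Big).
\end{multline*}
Expand $Q$ and apply this identity. With $Y=\nabla u_++J_-\nabla u_-$, we get
\begin{align}
Q={}&\sum_{i,k}\int\abs{L_i^\dagger u_k}^2+4\int\nabla^2\phi(Y,\bar Y)
-\int(L_+c_+)\abs{u_+}^2-\int(L_-c_-)\abs{u_-}^2 \label{expanded}\\
&+2\re\int\Big(2\br{J_-\nabla L_+\phi-\nabla L_-\phi,\nabla u_-}
-(L_-c_+)u_-\Big)\bar u_+. \notag
\end{align}

\emph{Step 2: lower order terms.} The key point is that
$\br{J_-\nabla\phi,\nabla\phi}=0$. Hence
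$$
c_-=L_-\phi=aL_-\rho,\qquad L_+\phi=(2na+4\rho a')+ae,\qquad
c_+=L_+\phi+4a^2\rho.
$$
From \eqref{sizes}, \eqref{radial} and \eqref{rho_bounds} we obtain
\begin{equation} \label{errors}
\begin{gathered}
\abs{L_+c_+-8na^2}\lesssim ab^3\mu,\qquad
\abs{L_-c_-}\lesssim ab\eps^2d,\\
\abs{L_-c_+}+\abs{ac_-}\lesssim ab^2\eps\mu^{3/2},\\
\abs{\br{J_-\nabla L_+\phi-\nabla L_-\phi,\nabla u_-}}\lesssim
ab^2d\big(\abs{Du_-}+\eps\abs{\nabla u_-}\big).
\end{gathered}
\end{equation}
Compare these with \eqref{controlled}, using $d\leq(\mu/a)^{1/2}$. Each term
gains a factor $b^3a^{-1/2}\leq\tau^{-1/2}$. Also
$\nabla^2\phi\geq a\nabla^2\rho$, since $a'\geq0$. Therefore \eqref{expanded}
and \eqref{hessian} give
\begin{align}
Q+C\tau^{-1/2}N^2\geq{}&\sum_{i,k}\int\abs{L_i^\dagger u_k}^2
+4\int a\abs{D'u_++Du_-}^2 \label{midway}\\
&+4c\int a\eps^2d^2\abs{Y^\perp}^2-8n\int a^2\abs{u_+}^2. \notag
\end{align}

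\emph{Step 3: the square in \eqref{midway}.} For $Z(x,y)\in T_xX$ put
$\mdiv'Z=\mdiv(Z,-\Pi^{-1}Z)$, so that $-\mdiv'$ is the transpose of $D'$ for
$dV$. The mixed second derivatives cancel in $\mdiv'Du$, and so
$$
\mdiv'Du=L_-u+O(\eps d\abs{\nabla u}).
$$
Moreover $\br{D'\phi,Du}=2\br{J_-\nabla\phi,\nabla u}$ and
$\abs{D'a}\lesssim abd$. It follows that
$$
e^{-\phi}\mdiv'(ae^{\phi}Du_-)=aL_-^\dagger u_--ac_-u_-
+O\big(abd(\abs{Du_-}+\eps\abs{\nabla u_-})\big).
$$
The last two terms have the same bounds as in \eqref{errors}. Integrating by
parts, we get
\begin{align*}
8\re\int a\br{Du_-,D'\bar u_+}
&\geq-8\abs{(L_-^\dagger u_-,au_+)}-C\tau^{-1/2}N^2\\
&\geq-\frac89\int\abs{L_-^\dagger u_-}^2-18\int a^2\abs{u_+}^2
-C\tau^{-1/2}N^2.
\end{align*}
Next, $\abs{D'\phi}^2=4a^2d^2$ and
$\mdiv'(aD'\phi)=2\mdiv(a^2\nabla\rho)\geq4na^2$. Expanding
$\int a\abs{D'u_++\kappa u_+D'\phi}^2\geq0$ with $0<\kappa<1$ gives
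$$
\int a\abs{D'u_+}^2\geq
\int\big(4n\kappa a^2+4\kappa(1-\kappa)a^3d^2\big)\abs{u_+}^2.
$$
Take $\kappa=15/16$. The total coefficient of $\int a^2\abs{u_+}^2$ in
\eqref{midway} is then $15n-8n-18$, which is positive because $n\geq3$. Thus
$$
\sum_{i,k}\int\abs{L_i^\dagger u_k}^2+\int\big(a^2\mu\abs{u_+}^2
+a\abs{Du_-}^2+a\eps^2d^2\abs{Y^\perp}^2\big)\lesssim Q+\tau^{-1/2}N^2.
$$

\emph{Step 4: conclusion.} Note that
$\int\abs{L_i^\dagger u_k}^2=\norm{L_iw_k}^2$. By \eqref{caccioppoli} with
$\beta=a$, the left side of the last estimate also controls
$\norm{a^{1/2}\nabla w_+}^2$ and $\int a\abs{\nabla u_+}^2$. Since
$\abs{\nabla^\perp u_-}\leq\abs{Y^\perp}+\abs{\nabla u_+}$, it then controls
$\int a\eps^2d^2\abs{\nabla^\perp u_-}^2$. The operators $D$ and
$\nabla^\perp$ commute with $e^\phi$, so Lemma \ref{lemma_scalar} applied to
$w_+$ and $w_-$ gives $N^2\lesssim Q+\tau^{-1/2}N^2$. The result follows for
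$\tau$ large.
\end{proof}

Duality now produces joint solutions for $P_1=-\Delta_x+V_1(x)$ and
$P_2=-\Delta_y+V_2(y)$.

\begin{prop} \label{prop_solvability}
There are $C_0,\eta>0$, depending only on $n$, $R$ and the $A_k$, with the
following property. Suppose that
$$
V_j=V_j'+V_j'',\qquad \abs{V_j'}\leq A\eps,\qquad
\norm{V_j''}_{L^p(X)}\leq\eta.
$$
Let $\tau\geq\tau_0$, where $\tau_0$ depends only on $n$, $R$, the $A_k$ and
$A$. If $H_0$, $P_1H_0$ and $P_2H_0$ belong to $\cH$, then there is a joint
solution $H\in\cH$ with
$$
\norm{H-H_0}\leq C_0\big(\norm{\eps^{-1}P_1H_0}+\norm{\eps^{-1}P_2H_0}\big).
$$
\end{prop}
\begin{proof}
Put $P_\pm=P_1\pm P_2$, and for $w=(w_+,w_-)$ define
$$
\cA H=(P_+H,P_-H),\qquad \cB w=P_+w_--P_-w_+.
$$
These make sense in distributions since $V_j\in L^2_{loc}$. With their maximal
domains, $\cA:\cH\to\cH^2$ and $\cB:\cH^2\to\cH$ are closed and densely
defined. Testing against product functions shows that $\cB\cA=0$. Write
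$\tn{w}=\tn{w_+}+\tn{w_-}$. We have
$\norm{V_j'w_\pm}\lesssim A\tau^{-1/2}\tn{w_\pm}$, so Proposition
\ref{prop_carleman} and Lemma \ref{lemma_potential} give
\begin{equation} \label{basic}
\tn{w}\leq C(\norm{\cA^*w}+\norm{\cB w})
\end{equation}
if $\eta$ is small and $\tau$ is large. This holds for test functions, and
hence for compactly supported $w\in H^2$.

We claim that \eqref{basic} holds, with $C$ replaced by $2C$, for all $w$ in
the domains of $\cA^*$ and $\cB$. In proving the claim we allow other
constants to depend on $\tau$ and $\inf\eps$. The system $(\cA^*,\cB)$ is
elliptic, since its principal symbol has determinant
$\sigma(L_+)^2+\sigma(L_-)^2$. The potentials are locally bounded relative to
the Laplacian, with relative bound zero. Thus $w\in H^2_{loc}$, and interior
estimates on balls of radius comparable to $1/a$ give
$a^{-1}\abs{\nabla w}\in\cH$.

Let $\theta_k=(1+b/k)^{-8}$ and $w^k=\theta_kw$. Then
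$b^2(\abs{\nabla w^k}+a\abs{w^k})\in\cH$. Choose compactly supported cutoffs
$\zeta$ that exhaust $\cT$ and satisfy
$\abs{\nabla\zeta}+\abs{\nabla^2\zeta}\lesssim b^2$. One may take a cutoff in
$b$ times a cutoff in the distance from $x$ to a fixed point. By dominated
convergence $\zeta w^k\to w^k$ in the graph norm of $(\cA^*,\cB)$. Hence
\eqref{basic} holds for $w^k$, and $\tn{w^k}<\infty$. Now
$\abs{\nabla\theta_k}+\abs{\nabla^2\theta_k}\lesssim k^{-1}b^3\theta_k$, so the
commutators of $\cA^*$ and $\cB$ with $\theta_k$, applied to $w$, have norms
$$
\lesssim k^{-1}\norm{b^3(\abs{\nabla w^k}+a\abs{w^k})}
\lesssim k^{-1}\tn{w^k}.
$$
Here we used $b^3\leq a^{1/2}$, $a\lesssim\tau\mu$ and $\inf\eps>0$. For large
$k$ the commutators can be absorbed, and Fatou's lemma proves the claim.

Let $F=\cA H_0\in\ker\cB$. For $w$ in the domain of $\cA^*$, let $w'$ be its
orthogonal projection to $\ker\cB$. Then $w-w'$ is orthogonal to the range of
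$\cA$, so $\cA^*w'=\cA^*w$. Therefore
$$
\abs{(w,F)}=\abs{(w',F)}\leq\norm{\eps^{-1}F}\,\tn{w'}
\leq2C\norm{\eps^{-1}F}\,\norm{\cA^*w}.
$$
The Hahn--Banach theorem gives $H'\in\cH$ with $\cA H'=F$ and
$\norm{H'}\leq2C\norm{\eps^{-1}F}$. Take $H=H_0-H'$.
\end{proof}

\section{Solutions with prescribed values on the diagonal} \label{sec_solutions}

We now work in $\mR^n$. Let $B=B(0,1/2)$, and for $0<\delta<1/8$ put
$$
O_\delta=B\cap\{x_n>2\delta\},\qquad Z=\overline{B(0,1/4)}\cap\{x_n\geq0\}.
$$

\begin{prop} \label{prop_solutions}
There is $\gamma_0=\gamma_0(n)>0$ with the following property. Let $g$ be a
smooth metric on $\mR^n$ that is Euclidean outside $B(0,3/4)$ and within
$\gamma_0$ of the Euclidean metric in $C^2$. Let $q_j\in L^p(B)$ and
$P_j=-\Delta_g+q_j$. For each $\delta$ there is a ball $B_0\subset B$ centered
at $0$ such that, whenever $P_ju_j=0$ in $B$ and $\alpha\in C_c^\infty(B_0)$,
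there are joint solutions $H_\nu\in L^2(B\times B)$ with
$$
\norm{H_\nu}_{L^2(O_\delta\times O_\delta)}\to0,\qquad
H_\nu(z,z)\to(\alpha u_1u_2)(z)\ \text{ in } L^2(Z)
$$
as $\nu\to\infty$.
\end{prop}
\begin{proof}
\emph{Step 1: conformal metrics.} Put $t=x_n+1$, $X=\{t>0\}$ and
$s=1-e^{\delta-x_n}$. For $\nu\geq1$ define
$$
E=\nu\big(\sqrt{s^2+1/\nu}-s\big),\qquad r=te^{-E},\qquad
G=r^{-2}g,\qquad \eps=\tfrac12e^{-E}.
$$
We will show that \eqref{curv} and \eqref{hardy} hold with constants
independent of $\nu$. The function $E$ is positive, and it is convex and
decreasing in $s$. It is bounded on $X$ for each $\nu$, so $\inf\eps>0$. Also
\begin{equation} \label{esize}
E\leq\frac{1}{2s}\ \text{ if } s>0,\qquad
0\leq E-2\nu\abs{s}\leq\sqrt\nu\ \text{ if } s<0.
\end{equation}
The metric $G\geq t^{-2}g$ is complete.

Let $\sigma=-\log r$, and let dots denote derivatives in $t$. Since
$\ddot s=-\dot s<0$, we have $\ddot E\geq-\dot E\geq0$. Thus
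$$
\abs{\dot\sigma}=\abs{\dot E}+t^{-1},\qquad
\ddot\sigma\geq\abs{\dot E}+t^{-2}.
$$
The quantity $m_0=\min(\ddot\sigma,\dot\sigma^2)$ is therefore at least
$t^{-2}$. In the strip $1/4\leq t\leq7/4$, outside which $g$ is Euclidean, it
is also at least $c(1+\abs{\dot\sigma})$ for an absolute constant $c>0$. For a
two-plane $\pi$, the formula for a conformal change of metric reads
$$
r^{-2}\sec_G(\pi)=\sec_g(\pi)-\tr_\pi\nabla_g^2\sigma
-\abs{(\nabla_g\sigma)_{\pi^\perp}}_g^2.
$$
Here $\nabla_g^2\sigma=\ddot\sigma\,dt^2+\dot\sigma\nabla_g^2t$. The right
side is at most $-m_0\abs{dt}_g^2$, plus an error
$C\gamma_0(1+\abs{\dot\sigma})$ in the strip. If $\gamma_0$ is small, it
follows that $\sec_G\leq-r^2m_0/2\leq-\eps^2$.

From $2s=E^{-1}-E/\nu$ we get $dE/ds=-2E^2/(1+E^2/\nu)$. Repeated
differentiation gives $\abs{(t\partial_t)^kE}\leq C_k(1+E)^{C_k}$, uniformly
in $\nu$. The metric $t^{-2}g$ is hyperbolic outside a compact set, and
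$G=e^{2E}t^{-2}g$. Hence
$$
\abs{\nabla^k\Rm}_G\leq C_ke^{-(k+2)E}(1+E)^{C_k},\qquad
\abs{\nabla\log\eps}_G\leq Ce^{-E}(1+E)^C,
$$
which proves \eqref{curv}. Finally, $\omega=r^{2-n}$ satisfies
$-\partial_t(\omega/t)\geq2\omega/t^2$. Integration by parts in $t$ gives
$\int\omega t^{-2}m^2\,dx\leq\int\omega\abs{\partial_tm}^2\,dx$, and this
implies \eqref{hardy}.

Extend $q_j$ by zero. By conformal covariance,
$$
r^{\frac{n+2}{2}}P_ju=\tilde P_j\big(r^{\frac{n-2}{2}}u\big),\qquad
\tilde P_j=-\Delta_G+V_j,
$$
where $V_j=r^2q_j+\frac{n-2}{4(n-1)}(\mathrm{Scal}_G-r^2\mathrm{Scal}_g)$. Put
$V_j''=r^2q_j1_{\{\abs{q_j}>\Lambda\}}$. Since $2-n/p=1/2$, we have
$$
\norm{V_j''}_{L^p(dV_G)}=
\norm{r^{1/2}q_j1_{\{\abs{q_j}>\Lambda\}}}_{L^p(dV_g)},\qquad
\abs{V_j-V_j''}\leq C_\Lambda\eps.
$$
The norm tends to zero as $\Lambda\to\infty$, uniformly in $\nu$. Thus
Proposition \ref{prop_solvability} applies for every $R$, with $C_0$ and
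$\tau_0$ independent of $\nu$. We write
$\tilde H=(r(x)r(y))^{(n-2)/2}H$, so that joint solutions $H$ for $P_j$
correspond to joint solutions $\tilde H$ for $\tilde P_j$.

\emph{Step 2: solutions in a tube.} In this step implied constants are
independent of $\nu$. By \eqref{esize}, $r$ is comparable to $1$ on the convex
set $O_\delta$. So we can fix $R\geq1$ such that
$O_\delta\times O_\delta\subset\{d\leq R/2\}$ for all $\nu$. We also fix
$\tau=\tau_0$. On $\cT$ we have $r(x)\approx r(y)$, because
$\abs{\nabla\log r}_G\lesssim1$.

The function $r$ increases with $x_n$. Let $r_0$ and $r_1$ be its values at
$x_n=0$ and at $x_n=\delta_1$, where $0<\delta_1<\delta$. By \eqref{esize},
the limit of $\log r_1/\log r_0$ as $\nu\to\infty$ is close to $1$ when
$\delta_1$ is small. We can therefore fix $\delta_1$ so that
\begin{equation} \label{rlimit}
r_1\to0,\qquad r_1^{n-2}r_0^{4-n}\to0\qquad\text{as }\nu\to\infty.
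\end{equation}
Let $B_0=B(0,\delta_1)$. Choose $\alpha_1\in C_c^\infty(B_0)$ equal to $1$ on
$\supp\alpha$, and put
$$
H_0(x,y)=(\alpha u_1)(x)\,(\alpha_1u_2)(y).
$$
The functions $P_1(\alpha u_1)$ and $P_2(\alpha_1u_2)$ are in $L^2$ and are
supported in $B_0$, where $\eps\approx r$. Balls of radius $R$ have bounded
$G$-volume, and $dV_G=r^{-n}dV_g$. Consequently
$$
\norm{\eps^{-1}\tilde P_1\tilde H_0}^2\lesssim
\int r^{-2}r^{2n}\abs{P_1(\alpha u_1)}^2r^{-n}\,dV_g\lesssim r_1^{n-2},
$$
and likewise for $\tilde P_2$. Proposition \ref{prop_solvability} gives a
joint solution $\tilde H\in\cH$ with
\begin{equation} \label{correction}
\int_{\{d\leq R/2\}}\abs{\tilde H-\tilde H_0}^2\,dV_G\,dV_G\lesssim r_1^{n-2}.
\end{equation}
Since $H_0=0$ on $O_\delta\times O_\delta$, it follows that
$\norm{H}_{L^2(O_\delta\times O_\delta)}\to0$.

For $z\in Z$, let $B_z$ be the $G$-ball of radius $1/10$ about $z$. It lies in
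a fixed compact subset of $B$ and has Euclidean diameter $O(r(z))$. If it
meets $B_0$ then $r(z)\lesssim r_1$. In all cases we thus have
$$
\abs{H_0(x,y)-\alpha(z)u_1(x)u_2(y)}\lesssim r_1\quad
\text{on } B_z\times B_z.
$$
The interior bound for joint solutions holds on $B_z\times B_z$ uniformly in
$z$ and $\nu$, since $G$ has uniformly bounded geometry and the $V_j$ are
uniformly bounded in $L^p(B_z,dV_G)$. Applying it to
$H-\alpha(z)u_1\otimes u_2$ gives
$$
\abs{H(z,z)-(\alpha u_1u_2)(z)}^2\lesssim r_1^2+r(z)^{4-2n}
\int_{B_z\times B_z}\abs{\tilde H-\tilde H_0}^2\,dV_G\,dV_G.
$$
Integrate over $Z$ against $dV_g=r^ndV_G$. Since $r_0\leq r\lesssim1$ on $Z$,
\eqref{correction} and \eqref{rlimit} yield
$$
\int_Z\abs{H(z,z)-(\alpha u_1u_2)(z)}^2\,dV_g\lesssim
r_1^2+r_1^{n-2}\max(1,r_0^{4-n})\to0.
$$

\emph{Step 3: approximation by solutions on $B\times B$.} Fix $\nu$, and
choose $R'>R$ with $\overline B\times\overline B\subset\{d<R'\}$. Let $\theta$
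be a smooth function of $\rho$ that equals $1$ for $d\leq0.7R$ and $0$ for
$d\geq0.8R$. By interior estimates, the functions
$\tilde P_j(\theta\tilde H)$ are square integrable. They are supported in
$\{0.7R\leq d\leq0.8R\}$. Apply Proposition \ref{prop_solvability} to
$\theta\tilde H$ in the tube of radius $R'$, and let $\tau\to\infty$. The
constant $C_0$ does not depend on $\tau$, and $\phi/\tau$ is a fixed strictly
increasing function of $d$. Hence the resulting joint solutions converge to
$\tilde H$ in $L^2(\{d\leq0.6R\})$, and so also uniformly on compact subsets
of $\{d<0.6R\}$. They are square integrable on $B\times B$. Let $H_\nu$ be one
of them, transformed back to the metric $g$, that is within $1/\nu$ of $H$ in
both norms of the statement.
\end{proof}

\section{Localizing the orthogonality relation} \label{sec_local}

We first record a Carleman estimate for a single operator $P=-\Delta_g+q$ with
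$q\in L^p$. Let $\psi_0$ be a smooth function without critical points on the
closure of a coordinate ball, and let $\psi=e^{\lambda\psi_0}-1$ with
$\lambda$ large. The classical estimate of H\"ormander (\cite[Chapter 28]{H},
\cite{LRL}) states that, for $v\in H^2$ compactly supported in the ball and
$\tau$ large,
\begin{equation} \label{classical}
\tau^{3/2}\norm{e^{\tau\psi}v}_{L^2}+\tau^{-1/2}\norm{e^{\tau\psi}v}_{H^2}
\leq C\norm{e^{\tau\psi}Pv}_{L^2}
\end{equation}
when $q=0$. The Gagliardo--Nirenberg inequality gives
$\norm{qv}_{L^2}\leq
C\norm{q}_{L^p}\norm{v}_{L^2}^{1/4}\norm{v}_{H^2}^{3/4}$. Writing $q$ as a
bounded function plus a small one in $L^p$, we see that \eqref{classical}
holds for every $q\in L^p$. By the usual chain of balls argument \cite{LRL},
this implies unique continuation in the following form. If $Pw=0$ in a
connected open set $\Omega$, and $\omega,\omega'\subset\subset\Omega$ are
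nonempty and open, then
\begin{equation} \label{smallness}
\norm{w}_{L^2(\omega')}\leq
C\norm{w}_{L^1(\omega)}^{\kappa}\norm{w}_{L^2(\Omega)}^{1-\kappa}
\end{equation}
with $C$ and $\kappa\in(0,1)$ independent of $w$. The $L^1$ norm replaces the
customary $L^2$ norm by interpolation with the interior $L^\infty$ bound.

For the rest of this section, let $f$ satisfy the hypothesis of Theorem
\ref{thm_density}, and suppose that $f\neq0$.

Extend $g$ to an exterior collar, and push the boundary out by a small smooth
bump function supported in $\Gamma$ with connected positivity set. This gives
a smooth manifold $M'\supset M$ such that $U=(M')^{\mathrm{int}}\setminus M$
is nonempty and connected. Fix a ball $U_0\subset\subset U$, and extend $f$ by
zero. Among all extensions of $q_j$ that are bounded in $U$, choose one for
which the Dirichlet kernel of $P_j=-\Delta_g+q_j$ on $M'$ has least dimension.

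This kernel is trivial. Indeed, suppose that it has a basis $e_1,\dots,e_N$
with $N\geq1$. The operator $P_j$ is Fredholm of index zero and symmetric for
the bilinear pairing. After adding $t\bar e_1^{\,2}1_{U_0}$ to the potential,
the kernel is therefore isomorphic to that of a matrix
$t(\int_{U_0}\bar e_1^{\,2}e_ke_l\,dV)_{k,l}+O(t^2)$. By unique continuation
this matrix is nonzero for small $t\neq0$, which contradicts minimality.

Let $R_j$ be the inverse of $P_j$ with Dirichlet conditions on $M'$. It maps
$L^2$ to $H^2$ and $L^p$ to $W^{2,p}\subset L^\infty$. Let $W$ be the
component of $(M')^{\mathrm{int}}\setminus\supp f$ containing $U$, and put
$K=M'\setminus W$. We claim that
\begin{equation} \label{orthogonality}
R_1(fR_2h)=R_2(fR_1h)=0\quad\text{in } W
\end{equation}
for all $h\in L^p$ with compact support in $W$. If $h_1,h_2$ are supported in
$U$, then $R_jh_j|_M\in\cS_{q_j}^\Gamma$, so $\int f(R_1h_1)(R_2h_2)\,dV=0$.
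This says that $R_1(fR_2h_2)$ vanishes in $U$. By unique continuation it
vanishes in $W$, and so the same integral is zero for $h_1$ supported in $W$.
Repeating the argument with the indices exchanged allows $h_2$ to be supported
in $W$ as well. This proves \eqref{orthogonality}.

Since $f\neq0$, the set $W$ has boundary points in the interior of $M'$.
Enlarging a small geodesic ball in $W$ until it touches $\partial W$, we find
an interior point of $M'$ that lies in $\supp f$, and near which $K$ is on one
side of a smooth hypersurface through the point. Choose coordinates centered
there, with $g_{ik}(0)=\delta_{ik}$ and $K\subset\{x_n\geq\abs{x'}^2\}$ near
$0$. Dilate the coordinates, and multiply $g$ and the $q_j$ by the
corresponding constants. Since $p>n/2$, a sufficiently strong dilation
achieves the following:
\begin{enumerate}
\item[(a)] on $B=B(0,1/2)$ the metric is the restriction of a metric as in
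Proposition \ref{prop_solutions}, and $\overline B$ is an interior coordinate
ball disjoint from $\overline{U}_0$;
\item[(b)] $0\in\supp f$, and $K\cap B\subset\{x_n\geq c\abs{x'}^2\}$ for some
$c>0$;
\item[(c)] the norms $\norm{q_j}_{L^p(B)}$ are so small that the solution of
$P_ju=0$ in $B$ with boundary value $1$ has no zeros.
\end{enumerate}

The next lemma extends \eqref{orthogonality} from global solutions to local
ones.

\begin{lemma} \label{lemma_cross}
Let $B_1=B(0,1/8)$. There is a ball $B_2\subset B_1$ centered at $0$ such that
for every $u\in L^2(B_1)$ with $P_1u=0$ there is $v\in L^2(B_2)$ with
$$
P_2v=fu,\qquad v=0\text{ in } B_2\cap W,\qquad
\norm{v}_{L^2(B_2)}\leq C\norm{u}_{L^2(B_1)}.
$$
The same holds with $P_1$ and $P_2$ interchanged.
\end{lemma}
\begin{proof}
Assume that $\norm{u}_{L^2(B_1)}=1$. Let $B'=B(0,1/16)$, and let
$\chi\in C_c^\infty(B_1)$ equal $1$ near $\overline{B'}$. For $F\in L^2(B')$,
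extended by zero,
$$
\int uF\,dV=\int\chi u\,P_1R_1F\,dV=\int(R_1F)[P_1,\chi]u\,dV.
$$
The function $R_1F$ is a solution in the connected set
$(M')^{\mathrm{int}}\setminus\overline{B'}$. By \eqref{smallness} and Young's
inequality, there is $m>0$ such that for all integers $k\geq1$
$$
\Big|\int uF\,dV\Big|\leq2^{-k}\norm{F}_{L^2}+C2^{mk}\norm{R_1F}_{L^1(U_0)}.
$$
The Hahn--Banach theorem then gives $h_k\in L^\infty(U_0)$ with
$$
\norm{u-R_1h_k}_{L^2(B')}\leq2^{-k},\qquad\norm{h_k}_{L^\infty}\leq C2^{mk}.
$$
Put $h_0=0$, $u^k=R_1(h_k-h_{k-1})$ and $v^k=R_2(fu^k)$. On
$B''=B(0,1/32)$ we have $u=\sum u^k$, and interior estimates give
$\norm{u^k}_{L^\infty(B'')}\leq C2^{-k}$. Hence
$$
\norm{P_2v^k}_{L^2(B'')}\leq C2^{-k},\qquad\norm{v^k}_{H^2(M')}\leq C2^{mk},
$$
and $v^k=0$ in $W$ by \eqref{orthogonality}.

Let $\chi_1\in C_c^\infty(B'')$ equal $1$ near $0$, and apply
\eqref{classical} to $\chi_1v^k$ with $\psi=e^{-\lambda x_n}-1$. By (b), we
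have $\psi\leq0$ on $K\cap B$ and $\psi\leq-c_1<0$ on
$K\cap\supp\nabla\chi_1$. Thus
$$
\norm{e^{\tau\psi}\chi_1v^k}_{L^2}\leq C(2^{-k}+e^{-c_1\tau}2^{mk}).
$$
Take $\tau=\Lambda k$, with $\Lambda$ so large that the right side is
$O(2^{-k})$. Then choose $B_2$ so small that $\chi_1=1$ and
$e^{-\Lambda\psi}\leq2^{1/2}$ on $B_2$. We get
$\norm{v^k}_{L^2(B_2)}\leq C2^{-k/2}$, and $v=\sum v^k$ has the required
properties.
\end{proof}

Fix $\chi_0\in C_c^\infty(B(0,1/4))$ with $\chi_0=1$ on $B_1$. We now show
that the integral of $f$ against a joint solution near $0$ is controlled by
values taken away from $0$ in both variables.

\begin{prop} \label{prop_local}
There are $\delta,C>0$ such that every joint solution $H\in L^2(B\times B)$
satisfies
$$
\Big|\int f(z)\chi_0(z)^2H(z,z)\,dV_g\Big|\leq
C\norm{H}_{L^2(O_\delta\times O_\delta)}.
$$
\end{prop}
\begin{proof}
Let $\chi_2\in C_c^\infty(B_2)$ equal $1$ near $0$. By (b), the compact set
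$K\cap\supp\chi_0\cap\supp(1-\chi_2)$ lies in $\{x_n>0\}$. So for small
$\delta$ it is contained in $O'=B(0,1/3)\cap\{x_n>3\delta\}$. Let
$\theta\in C_c^\infty(O')$ equal $1$ near this set.

Let $u_j\in L^2(B)$ solve $P_ju_j=0$, and put
$$
z_j=R_j\big(\theta[P_j,\chi_0]u_j\big).
$$
Then $P_jz_j=0$ in $B_1$ and
$\norm{z_j}_{L^\infty(M')}\leq C\norm{u_j}_{L^2(O')}$. The function
$\chi_0u_j-z_j=R_j((1-\theta)[P_j,\chi_0]u_j)$ has its source compactly
supported in $W$. By \eqref{orthogonality} we have
$\int f(\chi_0u_1-z_1)(\chi_0u_2-z_2)\,dV=0$, that is,
\begin{equation} \label{threeterms}
\int f\chi_0^2u_1u_2=\int fz_1\chi_0u_2+\int fz_2\chi_0u_1-\int fz_1z_2.
\end{equation}
Let $v$ be the function associated with $z_1$ by Lemma \ref{lemma_cross}. Then
$$
\int fz_1\chi_0u_2=\int(\chi_0-\chi_2)fz_1u_2+\int v\,[P_2,\chi_2]u_2.
$$
Since $f$ and $v$ vanish in $W$, both integrands are supported in a fixed
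compact subset of $O'$. The second term on the right of \eqref{threeterms} is
treated symmetrically. We conclude that
\begin{equation} \label{bilinear}
\Big|\int f\chi_0^2u_1u_2\,dV_g\Big|\leq
C\norm{u_1}_{L^2(O')}\norm{u_2}_{L^2(O')}.
\end{equation}

Suppose now that $H$ is a finite sum of products of solutions. We may write
$H=\sum h_{kl}\,e_k^1\otimes e_l^2$, where $(e_k^j)_k$ are solutions in $B$
that are orthonormal in $L^2(O_\delta)$. Since $O'\subset\subset O_\delta$,
the interior $L^\infty$ bound gives $\sum_k\abs{e_k^j}^2\leq C$ on $O'$. By
\eqref{bilinear} and the Cauchy--Schwarz inequality, the integral in the
statement is at most
$$
C\Big(\sum_{k,l}\abs{h_{kl}}^2\Big)^{1/2}
=C\norm{H}_{L^2(O_\delta\times O_\delta)}.
$$
A general $H$ is a limit of such sums in $L^2(B\times B)$, and hence locally
uniformly.
\end{proof}

\section{Recovering the potential} \label{sec_proofs}

\begin{proof}[Proof of Theorem \ref{thm_density}]
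Suppose that $f\neq0$, and use the coordinates of Section \ref{sec_local}. Let
$\delta$ be given by Proposition \ref{prop_local}. Let $B_0\subset B_1$ be the
corresponding ball in Proposition \ref{prop_solutions}, and let $u_1,u_2$ be
the solutions without zeros from (c). For $\alpha\in C_c^\infty(B_0)$, insert
the joint solutions $H_\nu$ of Proposition \ref{prop_solutions} in Proposition
\ref{prop_local}. By (b), the function $f\chi_0^2\in L^2$ is supported in $Z$.
Letting $\nu\to\infty$ gives
$$
\int f\alpha u_1u_2\,dV_g=0.
$$
Since $\alpha$ is arbitrary, $f=0$ in $B_0$. This contradicts $0\in\supp f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Put $\Gamma=\Gamma_D\cap\Gamma_N$ and let $u_j\in\cS_{q_j}^\Gamma$. By
hypothesis there is $\tilde u\in H^2(M)$ with $(-\Delta_g+q_2)\tilde u=0$,
$\tilde u=u_1$ on $\partial M$, and $\partial_\nu\tilde u=\partial_\nu u_1$ on
$\Gamma_N$. We have $(-\Delta_g+q_2)(\tilde u-u_1)=(q_1-q_2)u_1$, so Green's
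formula gives
$$
\int_M(q_1-q_2)u_1u_2\,dV_g
=\int_{\partial M}\partial_\nu(u_1-\tilde u)\,u_2\,dS=0.
$$
Since $q_1-q_2\in L^p(M)\subset L^2(M)$, Theorem \ref{thm_density} shows that
$q_1=q_2$.
\end{proof}

\end{document}
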